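\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Alg}{\mathfrak{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}
\title{On the absence of many-body localization\\ in Landau levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The dynamics of interacting electrons confined to finitely many Landau levels
and subject to a random potential is considered. It is proved that such a
system is not many-body localized, in the sense that it obeys no logarithmic
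light cone: with probability close to one, a polynomially large part of a local
operator travels a distance of order $t^{1/3}$ in time $t$. This holds for
every strength of the disorder and every interaction that conserves the
particle number. The proof uses the commutator of the guiding center with a
potential wall low enough to be hidden in the disorder. A similar bound is
obtained for lattice fermions, without projection to a band, whose ground state
is gapped and has non-zero Hall conductance.
\end{abstract}

\section{Introduction and summary of results}
\label{sec:intro}

This paper deals with a two-dimensional gas of interacting electrons in a
strong magnetic field and a random potential. We ask whether the disorder can
bring such a gas to rest.

For independent electrons it cannot. Building on the work of Laughlin
\cite{La}, Halperin \cite{Ha} argued that the quantum Hall effect requires
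delocalized states in every Landau band. The divergence of a localization
length was proved by Bellissard, van Elst and Schulz-Baldes \cite{BES}.
Germinet, Klein and Schenker \cite{GKS} showed that the time-averaged $p$-th
moment of a wave packet grows at least like $T^{p/4-6}$; see \cite{PRR} for a
recent extension to Chern insulators. These proofs work with the one-particle
Fermi projection, and the rate comes from Wegner estimates and multiscale
analysis. They do not apply to an interacting gas at positive density.

We consider electrons restricted to $m$ Landau levels, with field operator
$\psi(x)$, density $\rho(x)=\psi^*(x)\psi(x)$ and Hamiltonian
\begin{equation}
H=H_0+\int V(x)\rho(x)\,dx,\qquad V(x)=\sum_{y\in\Lambda}v_y\,u(x-y).
\label{eq:ham}
\end{equation}
Here $\Lambda\subset\Z^2$ is finite but arbitrarily large, the $v_y$ are
independent random variables, and the translates of $u$ form a partition of
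unity. The term $H_0$ contains the kinetic energy and the interaction, for
instance $\frac12\iint W(x-y)\psi^*(x)\psi^*(y)\psi(y)\psi(x)\,dx\,dy$,
integrated over the sample. We assume only that it conserves the particle
number. We write $\tau_t(X)=e^{itH}Xe^{-itH}$.

The persistence of Anderson localization in the presence of interactions, at
all energy densities, is called many-body localization \cite{BAA,Im}. Its
dynamical expression is a logarithmic light cone,
\begin{equation}
\E\,\norm{\{\tau_t\psi(x),\psi^\#(y)\}}\le C(1+\abs t)^b e^{-\mu\abs{x-y}},
\qquad \psi^\#=\psi,\psi^*,
\label{eq:log}
\end{equation}
uniformly in the size of the sample. On a lattice, a bound of this type follows
from the customary description by local integrals of motion \cite{KCA}, and a
version of it has been proved for the XXZ chain at low energies \cite{EK}. We
take \eqref{eq:log} as the criterion, because it also makes sense in a Landau
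level, where there is no well localized orthonormal basis.

Nandkishore and Potter \cite{NP} predicted that a Landau level cannot be
many-body localized, however strong the disorder. Exact diagonalization by
Geraedts and Bhatt \cite{GB} and by Krishna, Ippoliti and Bhatt \cite{KIB}
supports the prediction. We prove it for the Hamiltonian \eqref{eq:ham}, in the
sense just described and with a rate. Let $\bar\ell_{L,T}$ be the weight of the
operators $\tau_t\psi(x)$ at distances larger than $L$ from $x$, integrated
over $\abs x\lesssim L$ and averaged over $\abs t\le T$; the definition is in
section \ref{sec:spread}. Theorem \ref{thm:main} states that
\begin{equation}
\Prob\bigl(\bar\ell_{L,T}\le c_0L^{-8}\bigr)\le C_0\,\frac{BL^3}{\lambda T},
\label{eq:summary}
\end{equation}
where $B$ is the magnetic field and $\lambda$ the strength of the disorder. The
constants depend neither on $H_0$ nor on the sample. It follows that
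\eqref{eq:log} is false, and that there is no light cone
$\abs{x-y}\lesssim t^a$ with $a<1/3$. The time scale $BL^3/\lambda$ in
\eqref{eq:summary} becomes shorter when the disorder is increased.

The method comes from the work of Fr\"ohlich, Graf and Walcher \cite{FGW} on
one-particle edge states. They use the guiding center as a conjugate operator
and observe that a confining wall gives its commutator with the Hamiltonian a
definite sign. There is no wall in the bulk of our sample. However, a wall of
height $1/L$ around a region of diameter $L$ cannot be told apart from a
fluctuation of the disorder, and it still drives a current. We explain this in
section \ref{sec:heur}. Section \ref{sec:tools} collects definitions and four
lemmas, and \eqref{eq:summary} is proved in section \ref{sec:landau}. In
section \ref{sec:lattice} we turn to lattice Hamiltonians of finite range,
which are not projected to a band. If the ground state is gapped and its Hall
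conductance, integer or fractional, is not zero, we again find spreading over a
distance $t^{1/3}$.

The closest rigorous results for interacting systems that we know of are those
of Kapustin and Fidkowski \cite{KF} and of Zhang, Levin and Bachmann
\cite{ZLB}. They show that the Hall conductance vanishes if the Hamiltonian is
a sum of commuting local terms. This rules out an exact algebraic structure,
but it does not rule out \eqref{eq:log}, and it gives no rate. De Roeck and
Huveneers \cite{DH} have argued that rare regions destabilize many-body
localization in any two-dimensional system; their argument is not a proof, and
its mechanism is different from ours. We also borrow from other sources. The
statistical invisibility of a shift of order $1/L$ is the idea behind the bound
of Chayes, Chayes, Fisher and Spencer \cite{CCFS}. Our use of three regions is
modeled on Kitaev's formula for the Chern number \cite{Ki}, and its stability
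under local dynamics is in the spirit of the many-body index theory of
\cite{BBDF2}. We do not prove thermalization or a positive conductivity, and we
do not claim that the exponent $1/3$ is optimal.

\section{The edge current argument revisited}
\label{sec:heur}

This section is heuristic, and the proofs do not depend on it.

The guiding center $Z$ of one electron commutes with the kinetic energy and
satisfies $[Z_1,Z_2]=i/B$. In a potential $V$ its velocity is therefore
\[
i[H,Z_1]=B^{-1}\partial_2V .
\]
In \cite{FGW}, $V$ is the sum of a wall and a weak disorder. On suitable energy
intervals the positive term due to the wall outweighs the other one. Bound
states are then impossible, since the commutator would have expectation zero in
them.

In the present problem the disorder is not weak, and an interval of one-particle
energies has no meaning. We single out the relevant electrons by their position
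instead. Take three overlapping discs with diameters of order $L$, arranged as
in a Venn diagram. Raise the potential in the second disc by $\theta$. A gas at
infinite temperature with filling factor $\nu$ then carries an additional
current $\nu\theta/2\pi$ along the rim of this disc. Now increase $\nu$
slightly in the third disc. The rim of the second disc crosses that of the
first in two points, of which exactly one lies in the third disc. The currents
at these two points differ, so the charge in the first disc changes at a rate
proportional to $\theta$.

This rate is fixed by the commutator $[Z_1,Z_2]$. It does not depend on the
disorder or the interaction as long as nothing has moved over a distance $L$.
But the first disc holds only about $BL^2$ electrons. Hence either the system
with the wall or the system without it has spread over the distance $L$ by the
time $BL^2/\theta$. Comparing the two systems removes the contribution of $H$
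to the commutator, and this is why no smallness assumption is needed.

Finally, the mean of the potential over a disc fluctuates by about $\lambda/L$
from sample to sample. For $\theta$ of this size, the systems with and without
the wall are about equally likely. This gives the time $BL^3/\lambda$.

\section{Methods and tools}
\label{sec:tools}

\subsection{The algebra of observables}

Let $B>0$, and let $P$ be the projection in $L^2(\R^2)$ onto $m\ge1$ eigenspaces
of the Landau Hamiltonian $(p-A)^2$. Its kernel is continuous and satisfies
\begin{equation}
P(x,x)=\frac{mB}{2\pi},\qquad \abs{P(x,y)}\le Ce^{-B\abs{x-y}^2/8}.
\label{eq:gauss}
\end{equation}
We fix a real, bounded, compactly supported function $u$ with
$\sum_{y\in\Z^2}u(x-y)=1$, such as the indicator function of the unit square.
Until the end of section \ref{sec:landau}, constants denoted by $C$ depend only
on $P$ and $u$. The same is true of the constants implicit in $O(L^{-\infty})$,
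which stands for a quantity decreasing faster than any power of $L$.

Let $\Alg$ be the $C^*$-algebra of canonical anticommutation relations over the
range of $P$, and let $\psi(x)$ annihilate the function $P(\cdot,x)$. These are
bounded operators, and
\begin{equation}
\begin{gathered}
\{\psi(x),\psi^*(y)\}=P(x,y),\qquad [\rho(y),\psi(x)]=-P(x,y)\psi(y),\\
\int P(x,y)\psi(y)\,dy=\psi(x).
\end{gathered}
\label{eq:car}
\end{equation}
An element of $\Alg$ is \emph{neutral} if it is invariant under the gauge
transformations $\psi\mapsto e^{i\varphi}\psi$. An automorphism
\emph{conserves charge} if it commutes with them. In \eqref{eq:ham}, $H_0$ is
an arbitrary neutral self-adjoint element of $\Alg$, so $\tau_t$ conserves
charge.

The tracial state of $\Alg$ is denoted by $\av{\,\cdot\,}$. It describes
infinite temperature and half filling, and it is invariant under all
automorphisms. We set
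\[
\av{X;Y}=\av{XY}-\av X\av Y,\qquad \norm X_2=\av{X^*X}^{1/2}.
\]
Then $\norm{X^*}_2=\norm X_2$, and both $\norm{XY}_2$ and $\norm{YX}_2$ are at
most $\norm X\norm Y_2$.

For a real, bounded, compactly supported function $g$, the charge
$Q(g)=\int g(x)\rho(x)\,dx$ is the second quantization of $PgP$. By
\eqref{eq:gauss} and Wick's rule,
\begin{equation}
\norm{Q(g)}\le\frac{mB}{2\pi}\int\abs g,\qquad
\av{Q(g);Q(g)}=\frac14\tr(PgP)^2\le\frac{mB}{8\pi}\int g^2 .
\label{eq:Qbounds}
\end{equation}

\subsection{The guiding center and a positive commutator}
\label{sec:guiding}

Draw three unit circles about the vertices of an equilateral triangle of side
one. Any two of them cross in two points, one inside and one outside the third.
Thicken the circles to closed rings $S_1,S_2,S_3$, so thin that any two rings
meet in two small curvilinear rectangles which avoid the third ring. Then dilate
the figure until
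\begin{equation}
\text{no closed disc of radius $3$ meets all three rings.}
\label{eq:venn}
\end{equation}
Let $f_j$ be a smooth non-increasing function of the distance from the center
of $S_j$, equal to $1$ inside the ring and to $0$ outside, with $\nabla f_j$
supported in the interior of $S_j$. Choose $R_0$ such that the disc
$\abs x\le R_0$ contains all points within distance $4$ of the rings. These
choices are made once and for all.

At scale $L$ we use the charges $Q_j=Q(g_j)$, where
\[
g_1(x)=f_1(x/L),\qquad g_2(x)=\sum_{y\in\Z^2}f_2(y/L)\,u(x-y),\qquad
g_3(x)=f_3(x/L).
\]
The function $g_2$ is the wall, $Q_1$ plays the role of the conjugate operator,
and $Q_3$ selects the electrons. We always take $L$ so large that each $g_j$
equals $1$ inside the ring $LS_j$ and $0$ outside. By \eqref{eq:Qbounds},
\begin{equation}
\norm{Q_j}\le CL^2,\qquad \norm{Q_j-\av{Q_j}}_2\le CL .
\label{eq:Qj}
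\end{equation}

The commutator will be tested by means of the form
\[
\Omega(X,Y,Z)=\av{\,i[X,Y]\,Z\,}.
\]
Since the state is tracial, $\Omega$ is totally antisymmetric, and it is real on
self-adjoint arguments.

\begin{lemma}
\label{lem:static}
$\lim_{L\to\infty}\abs{\Omega(Q_1,Q_2,Q_3)}=m/8\pi$.
\end{lemma}

This is the relation $[Z_1,Z_2]=i/B$ in second quantized form. The calculation
is done in appendix \ref{sec:app}.

\subsection{Spreading of operators}
\label{sec:spread}

For an automorphism $\alpha$ of $\Alg$ let
\[
\Gamma_\alpha(x,y)=\norm{\{\alpha\psi(x),\psi(y)\}}_2^2
+\norm{\{\alpha\psi(x),\psi^*(y)\}}_2^2 .
\]
For $\alpha=\tau_t$ this is the out-of-time-order correlator at infinite
temperature. For independent electrons with one-particle Hamiltonian $h$ it
reduces to $\abs{e^{-ith}(x,y)}^2$. We define
\begin{equation}
\epsilon_\alpha(x)^2=\int_{\abs{y-x}\ge L}\frac{\abs{x-y}^3}{L^3}\,
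\Gamma_\alpha(x,y)\,dy,\qquad
\ell_L(\alpha)=\int_{\abs x\le R_0L}\epsilon_\alpha(x)^2\,dx,
\end{equation}
allowing the value $+\infty$, and
\begin{equation}
\bar\ell_{L,T}(H)=\frac1{2T}\int_{-T}^T\ell_L(\tau_t)\,dt .
\end{equation}
By \eqref{eq:gauss}, $\ell_L(\id)=O(L^{-\infty})$.

The next lemma says that $Q(g)$ acts as a multiple of the particle number on
operators located where $g$ is constant.

\begin{lemma}
\label{lem:charge}
Let $\alpha$ conserve charge, and let $g$ be equal to a constant $\kappa$ on
the disc of radius $L$ about $x$. Then
\[
\norm{[Q(g),\alpha\psi(x)]+\kappa\,\alpha\psi(x)}_2
+\norm{[Q(g),\alpha\rho(x)]}_2\le C\norm g_\infty L\,\epsilon_\alpha(x).
\]
\end{lemma}

\begin{proof}
Let $\chi=\alpha\psi(x)$, and assume $\epsilon_\alpha(x)<\infty$. From
\[
[\rho(y),\chi]=\psi^*(y)\{\psi(y),\chi\}-\{\psi^*(y),\chi\}\psi(y)
\]
and the Schwarz inequality we get
\begin{equation}
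\int_{\abs{y-x}\ge L}\norm{[\rho(y),\chi]}_2\,dy
\le C\int_{\abs{y-x}\ge L}\Gamma_\alpha(x,y)^{1/2}dy\le CL\,\epsilon_\alpha(x).
\label{eq:l1}
\end{equation}
In particular, $\int[\rho(y),\chi]\,dy$ converges in the norm
$\norm{\cdot}_2$. Its value is $-\chi$. Indeed, let $Y$ be a monomial in the
fields in which the number of creation operators exceeds that of annihilation
operators by $n$. By \eqref{eq:car}, $\int[\rho(y),Y]\,dy=nY$, and therefore
\[
\int\av{Y[\rho(y),\chi]}\,dy=-\int\av{[\rho(y),Y]\chi}\,dy=-n\av{Y\chi}
=-\av{Y\chi}.
\]
The last step holds because $\av{Y\chi}=0$ for $n\ne1$, by gauge invariance.
The monomials span a dense subspace, so the claim follows. Thus
\[
[Q(g),\chi]+\kappa\chi=\int(g(y)-\kappa)\,[\rho(y),\chi]\,dy=:r,
\]
and \eqref{eq:l1} bounds $\norm r_2$. The second estimate follows from
$[Q(g),\chi^*\chi]=\chi^*r-r^*\chi$.
\end{proof}

For a neutral self-adjoint $X$ and a measurable set $E\subset\R^2$, we measure
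the weight of $X$ in $E$ by
\[
w(X;E)=\Bigl(\int_E\norm{[X,\psi(x)]}_2^2\,dx\Bigr)^{1/2}.
\]
Operators that live in complementary regions are almost uncorrelated:

\begin{lemma}
\label{lem:cluster}
If $X$ and $K$ are neutral and self-adjoint and $E$ is bounded, then
\[
\abs{\av{X;K}}\le\sqrt2\,\bigl(w(X;E)\norm K_2+\norm X_2\,w(K;E^c)\bigr).
\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis of the range of $P$ that diagonalizes the compact
operator $P1_EP$. Let $\mu_k\in[0,1]$ be the eigenvalues and $\psi_k$ the
corresponding annihilation operators. Expanding $\psi(x)$ in this basis gives
\[
w(X;E)^2=\sum_k\mu_k\norm{[X,\psi_k]}_2^2,\qquad
w(K;E^c)^2=\sum_k(1-\mu_k)\norm{[K,\psi_k]}_2^2 .
\]
The ordered products $\gamma_S$ of finitely many of the Majorana operators
$\psi_k+\psi_k^*$ and $i(\psi_k-\psi_k^*)$ form an orthonormal basis for
$\norm\cdot_2$. Write $X=\sum X_S\gamma_S$ and $K=\sum K_S\gamma_S$. Only
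products of even length occur. Such a product anticommutes with the Majorana
operators it contains and commutes with all others. Since $X=X^*$, it follows
that
\[
\norm{[X,\psi_k]}_2^2\ge\sum_{S\text{ involves the mode }k}\abs{X_S}^2,
\]
and likewise for $K$.

Let $\mathcal S$ be the family of those $S$ which involve a mode with
$\mu_k\ge1/2$. Then $\sum_{S\in\mathcal S}\abs{X_S}^2\le2w(X;E)^2$. Every
non-empty $S\notin\mathcal S$ involves a mode with $1-\mu_k>1/2$, so the sum of
$\abs{K_S}^2$ over these $S$ is at most $2w(K;E^c)^2$. Now split
$\av{X;K}=\sum_{S\ne\emptyset}\overline{X_S}K_S$ accordingly and apply the
Schwarz inequality to each part.
\end{proof}

\subsection{Assumptions on the disorder}
\label{sec:disorder}

We assume that the $v_y$ are independent and have densities $p_y$ which are
absolutely continuous on $\R$ and satisfy
\begin{equation}
\int\frac{p_y'(v)^2}{p_y(v)}\,dv\le\frac1{\lambda^2}
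\label{eq:fisher}
\end{equation}
for some $\lambda>0$. For a Gaussian one can take $\lambda$ to be the standard
deviation. Compactly supported densities are allowed too, for instance squares
of smooth functions.

\begin{lemma}
\label{lem:shift}
Let $0\ne\phi\in\R^\Lambda$, and let $\abs\phi$ be its Euclidean norm.
\begin{enumerate}
\item[(i)] If $F$ is a bounded $C^1$ function of $v$ with bounded gradient,
then $\abs{\E\,\phi\cdot\nabla F}\le\norm F_\infty\abs\phi/\lambda$.
\item[(ii)] Let $G\subset\R^\Lambda$ be a Borel set such that
$\{\theta:v+\theta\phi\in G\}$ has Lebesgue measure at most $\delta$ for every
$v$. Then $\Prob(G)\le\delta\abs\phi/2\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=\prod_yp_y$. The random variables $p_y'(v_y)/p_y(v_y)$ are independent
and have mean zero. Hence
\[
\int\abs{\phi\cdot\nabla p}\,dv
=\E\,\Bigl\lvert\sum_y\phi_y\frac{p_y'(v_y)}{p_y(v_y)}\Bigr\rvert
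\le\frac{\abs\phi}\lambda .
\]
Part (i) follows by integration by parts. On almost every line $v+\theta\phi$
we have
\[
\int 1_G\,p\,d\theta\le\delta\sup_\theta p
\le\frac\delta2\int\abs{\phi\cdot\nabla p}\,d\theta ,
\]
and integration over the lines gives (ii).
\end{proof}

\section{Delocalization in Landau levels}
\label{sec:landau}

\subsection{The main estimate}

\begin{theorem}
\label{thm:main}
There are constants $c_0,L_0>0$, depending only on $P$ and $u$, and a numerical
constant $C_0$ with the following property. Let $H_0\in\Alg$ be neutral and
self-adjoint, and let the disorder be as in section \ref{sec:disorder}. If
$L\ge L_0$ and $\Lambda$ contains all lattice points with $\abs y\le R_0L$,
then for all $T>0$
\[
\Prob\bigl(\bar\ell_{L,T}(H)\le c_0L^{-8}\bigr)\le C_0\,\frac{BL^3}{\lambda T}.
\]
\end{theorem}

The theorem will follow from lemma \ref{lem:shift} and a deterministic
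statement: a Hamiltonian and its perturbation by a wall cannot both stay
localized for long.

\begin{prop}
\label{prop:wall}
There are constants $c_0,L_0>0$, depending only on $P$ and $u$, and a numerical
constant $C_1$ such that the following holds for $L\ge L_0$. If $H\in\Alg$ is
neutral and self-adjoint, $\theta\in\R$, $T>0$, and
\[
\bar\ell_{L,T}(H)\le c_0L^{-8},\qquad
\bar\ell_{L,T}(H+\theta Q_2)\le c_0L^{-8},
\]
then $\abs\theta\,T\le C_1BL^2$.
\end{prop}

For this we need to know that the commutator of lemma \ref{lem:static} keeps
its value when $Q_1$ and $Q_3$ are evolved, each with its own dynamics. This is
the main step of the proof.

\begin{prop}
\label{prop:inv}
Let $\alpha$ and $\beta$ be automorphisms that conserve charge, and let
\[
\epsilon^2=\ell_L(\alpha)+\ell_L(\alpha^{-1})+\ell_L(\beta)+\ell_L(\beta^{-1}).
\]
Then
\[
\abs{\Omega(\alpha Q_1,Q_2,\beta Q_3)-\Omega(Q_1,Q_2,Q_3)}
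\le CL^4\epsilon+O(L^{-\infty}).
\]
\end{prop}

The reason is geometric. By charge conservation, $\alpha Q_1-Q_1$ lives near
the first ring, and $[Q_2,\beta Q_3]$ lives near the intersection of the other
two. By \eqref{eq:venn} these regions are far apart.

\begin{proof}[Proof of proposition \ref{prop:inv}]
We may assume $\epsilon<\infty$. We enlarge $\epsilon$ by a term
$O(L^{-\infty})$, so that $\epsilon^2\ge\ell_L(\id)$ and so that all
contributions from the Gaussian tail of $P$ below are at most $\epsilon$. The
difference to be estimated is
\[
\Omega(\alpha Q_1-Q_1,Q_2,\beta Q_3)-\Omega(\beta Q_3-Q_3,Q_2,Q_1).
\]
The second term has the same form as the first, with the indices $1$ and $3$
exchanged and $(\alpha,\beta)$ replaced by $(\beta,\id)$. It is therefore
enough to treat the first. Since commutators have trace zero, it equals
$\av{X;K}$, where
\[
X=\alpha Q_1-Q_1,\qquad K=i[Q_2,\beta Q_3].
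\]
Let $d_j(x)$ be the distance from $x$ to $LS_j$, divided by $L$. We partition
the plane into
\[
E_1=\{d_2\le3,\ d_3\le2\},\qquad E_2=\{d_2>3\},\qquad
E_3=\{d_2\le3,\ d_3>2\}.
\]
We shall show that $X$ has little weight in $E_1$, and that $K$ is close to an
operator with little weight in $E_2\cup E_3$.

\emph{The operator $X$.} By \eqref{eq:Qj}, $\norm X_2\le CL$. If $x\in E_1$,
then $d_1(x)>3$ by \eqref{eq:venn}, so $g_1$ is equal to a constant $\kappa$ on
the disc of radius $L$ about $x$. We write
\[
[X,\psi(x)]=\alpha\bigl([Q_1,\alpha^{-1}\psi(x)]+\kappa\,\alpha^{-1}\psi(x)\bigr)
-\bigl([Q_1,\psi(x)]+\kappa\psi(x)\bigr).
\]
By lemma \ref{lem:charge}, its norm $\norm\cdot_2$ is at most
$CL(\epsilon_{\alpha^{-1}}(x)+\epsilon_\id(x))$. Therefore
\begin{equation}
w(X;E_1)\le CL\epsilon .
\label{eq:wX}
\end{equation}

\emph{Truncation of $K$.} Let
\[
Y'=\beta Q\bigl(g_31_{\{d_2\le1\}}\bigr),\qquad K'=i[Q_2,Y'].
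\]
Then $\norm{K'}_2\le2\norm{Q_2}\norm{Y'-\av{Y'}}_2\le CL^3$. By lemma
\ref{lem:charge} and the Schwarz inequality,
\begin{equation}
\norm{K-K'}_2\le\int_{d_2>1}g_3(z)\,\norm{[Q_2,\beta\rho(z)]}_2\,dz
\le CL\int g_3\,\epsilon_\beta\le CL^2\epsilon .
\label{eq:trunc}
\end{equation}

\emph{Commutators with $Q_2$.} Let $Y$ be neutral and self-adjoint with
$\norm Y\le CL^2$. Let $\kappa\in\{0,1\}$ and
$r(x)=[Y,\psi(x)]+\kappa\psi(x)$. The Jacobi identity and \eqref{eq:car} give
\[
[[Q_2,Y],\psi(x)]=[Q_2,r(x)]+\int P(x,y)\,g_2(y)\,r(y)\,dy .
\]
Let $E$ be a set such that $E$ or $E^c$ lies in the disc $\abs x\le R_0L$, and
let $E^+$ be the set of points within distance $L$ of $E$. We claim that
\begin{equation}
w(i[Q_2,Y];E)\le CL^2\Bigl(\int_{E^+}\norm{r(x)}_2^2\,dx\Bigr)^{1/2}
+O(L^{-\infty}).
\label{eq:jacobi}
\end{equation}
For the first term of the identity, use $\norm{Q_2}\le CL^2$. For the part of
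the integral with $y\in E^+$, use Young's inequality. In the remaining part,
$\abs{x-y}\ge L$, $\norm{r(y)}\le CL^2$, and one of the variables $x,y$ ranges
over an area $O(L^2)$. By \eqref{eq:gauss} this part contributes
$O(L^{-\infty})$.

\emph{The region $E_2$.} Take $Y=Y'$ and $\kappa=0$. As in the proof of lemma
\ref{lem:charge}, $\norm{[\beta\rho(z),\psi(x)]}_2\le
C\,\Gamma_\beta(z,x)^{1/2}$. If $x\in E_2^+$ and $d_2(z)\le1$, then
$\abs{x-z}\ge L$. Minkowski's inequality therefore yields
\[
\Bigl(\int_{E_2^+}\norm{r(x)}_2^2\,dx\Bigr)^{1/2}
\le C\int g_3\,\epsilon_\beta\le CL\epsilon ,
\]
and \eqref{eq:jacobi} gives $w(K';E_2)\le CL^3\epsilon$.

\emph{The region $E_3$.} Take $Y=\beta Q_3$. Let $E$ be the part of $E_3$
inside the ring $LS_3$, with $\kappa=1$, or the part outside, with $\kappa=0$.
If $x\in E^+$, then $\abs x\le R_0L$, and $g_3=\kappa$ on the disc of radius
$L$ about $x$. Lemma \ref{lem:charge}, applied to $\beta^{-1}$, gives
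$\norm{r(x)}_2\le CL\,\epsilon_{\beta^{-1}}(x)$. By \eqref{eq:jacobi},
$w(K;E_3)\le CL^3\epsilon$. Since $E_3$ has area $O(L^2)$, \eqref{eq:trunc}
shows that also $w(K-K';E_3)\le CL^3\epsilon$.

We have now shown that $w(K';E_1^c)\le CL^3\epsilon$. Lemma \ref{lem:cluster},
\eqref{eq:wX} and \eqref{eq:trunc} imply
\[
\abs{\av{X;K}}\le\norm X_2\norm{K-K'}_2
+\sqrt2\,w(X;E_1)\norm{K'}_2+\sqrt2\,\norm X_2\,w(K';E_1^c),
\]
and each term is at most $CL^4\epsilon$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:wall}]
Let $\tau$ and $\tau'$ be the dynamics of $H$ and $H+\theta Q_2$. Then
\begin{equation}
\frac d{ds}\,\tau'_s\tau_{T-s}Q_1=\theta\,\tau_s'\bigl(i[Q_2,\tau_{T-s}Q_1]\bigr).
\label{eq:duhamel}
\end{equation}
We integrate over $s$ and take the correlation with $Q_3$:
\begin{equation}
\av{\tau_T'Q_1-\tau_TQ_1;Q_3}
=-\theta\int_0^T\Omega(\tau_{T-s}Q_1,Q_2,\tau'_{-s}Q_3)\,ds .
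\label{eq:drift}
\end{equation}
Apply proposition \ref{prop:inv} with $\alpha=\tau_{T-s}$ and
$\beta=\tau'_{-s}$. The average of $\epsilon^2$ over $s\in[0,T]$ is
\[
2\bar\ell_{L,T}(H)+2\bar\ell_{L,T}(H+\theta Q_2)\le4c_0L^{-8}.
\]
The average of the integrand in \eqref{eq:drift} thus differs from
$\Omega(Q_1,Q_2,Q_3)$ by at most $2C\sqrt{c_0}+O(L^{-\infty})$. By lemma
\ref{lem:static}, we can fix $c_0$ and $L_0$ such that the right side of
\eqref{eq:drift} has modulus at least $\abs\theta\,Tm/16\pi$.

By \eqref{eq:Qbounds}, the modulus of the left side is at most
\[
2\av{Q_1;Q_1}^{1/2}\av{Q_3;Q_3}^{1/2}
\le\frac{mB}{4\pi}L^2\norm{f_1}_{L^2}\norm{f_3}_{L^2}.
\]
The proposition follows, with $C_1=4\norm{f_1}_{L^2}\norm{f_3}_{L^2}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $\phi_y=f_2(y/L)$. This vector is supported in $\Lambda$, and $\abs\phi$ is
at most a numerical constant times $L$. Replacing $v$ by $v+\theta\phi$ changes
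$H$ into $H+\theta Q_2$. Let $G$ be the set of $v$ for which
$\bar\ell_{L,T}(H)\le c_0L^{-8}$. It is a Borel set, because
$\Gamma_{\tau_t}(x,y)$ is continuous in $v,t,x,y$. By proposition
\ref{prop:wall}, the set $\{\theta:v+\theta\phi\in G\}$ has diameter at most
$C_1BL^2/T$ for every $v$. Lemma \ref{lem:shift}(ii) completes the proof.
\end{proof}

\subsection{Moments and light cones}

The many-body counterpart of the moments studied in \cite{GKS} is
\[
M_p(x,T)=\frac1{2T}\int_{-T}^Tdt\int\abs{x-y}^p\,\Gamma_{\tau_t}(x,y)\,dy .
\]

\begin{cor}
\label{cor:cone}
\begin{enumerate}
\item[(i)] Let $0<\delta<1$ and $L=(\delta\lambda T/C_0B)^{1/3}$, and assume
that $L$ and $\Lambda$ are as in theorem \ref{thm:main}. With probability at
least $1-\delta$, the average of $M_p(x,T)$ over $\abs x\le R_0L$ is at least
\[
\frac{c_0}{\pi R_0^2}\Bigl(\frac{\delta\lambda T}{C_0B}\Bigr)^{(p-10)/3}
\qquad\text{for all $p\ge3$.}
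\]
\item[(ii)] Let $0\le a<1/3$ and $b\ge0$, and let $\Phi$ decrease faster than
any power. For every $H_0$ and every sample containing a sufficiently large
disc about the origin, the bound
\[
\E\,\Gamma_{\tau_t}(x,y)\le(1+\abs t)^b\,
\Phi\Bigl(\frac{\abs{x-y}}{(1+\abs t)^a}\Bigr)
\]
fails for some $x,y,t$, with $x$ and $t$ in a bounded set that is independent
of $H_0$ and $\Lambda$. In particular, \eqref{eq:log} fails.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from $\bar\ell_{L,T}\le L^{-p}\int_{\abs x\le
R_0L}M_p(x,T)\,dx$. For (ii), take $T=2C_0BL^3/\lambda$. Theorem \ref{thm:main}
gives $\E\,\bar\ell_{L,T}\ge c_0L^{-8}/2$. If the bound held for
$\abs x\le R_0L$, $\abs t\le T$ and all $y$, we would have
$\E\,\bar\ell_{L,T}\le C'L^{-9}$, since $3a<1$, with $C'$ independent of $L$,
$H_0$ and $\Lambda$. This is impossible for large $L$. Finally, the fields are
bounded and $\norm\cdot_2\le\norm\cdot$, so \eqref{eq:log} implies a bound of
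this form with $a=0$.
\end{proof}

Since $x$ and $t$ in (ii) stay bounded as the sample grows, the spreading is a
property of the bulk and is not caused by the boundary of the sample.

We add three comments on the assumptions. First, $H_0$ may be random, provided
that it is independent of $v$, because theorem \ref{thm:main} can be applied
conditionally. So an arbitrarily weak component of the disorder of the form
\eqref{eq:ham} suffices. Second, the Hamiltonian entered only through
\eqref{eq:duhamel}, which holds for any strongly continuous group of
automorphisms and its perturbation by $\theta Q_2$. The theorem therefore also
holds for a charge conserving dynamics in infinite volume whenever such a group
exists; one conditions on all but finitely many $v_y$. Third, \eqref{eq:fisher}
excludes the uniform distribution on an interval. If the $p_y$ are only of
bounded variation, the proof of lemma \ref{lem:shift}(ii) applies with
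$\abs\phi/\lambda$ replaced by $\sum_y\abs{\phi_y}$ times the largest total
variation. Theorem \ref{thm:main} then holds with $L^4$ in place of $L^3$, and
\eqref{eq:log} is again excluded.

\section{The lattice}
\label{sec:lattice}

For a lattice Hamiltonian that is not projected to a band, the densities
commute, and lemma \ref{lem:static} has no analogue at infinite temperature.
The wall still drives a current in a quantum Hall ground state. We therefore
replace the weight $Q_3$ by a droplet of such a state, surrounded by vacuum.

\subsection{Hamiltonian and Hall conductance}

Let $\Lambda=(\Z/M\Z)^2$, with distances measured in the maximum norm. Each
site $y$ carries fermions $\psi_{y,1},\dots,\psi_{y,m}$ with charge
$n_y=\sum_k\psi_{y,k}^*\psi_{y,k}$. Let
\[
H=\sum_{x\in\Lambda}h_x+\sum_{y\in\Lambda}v_yn_y .
\]
The $h_x$ are non-random, neutral and self-adjoint, are supported within
distance $r_0$ of $x$, and satisfy $\norm{h_x}\le J$. The $v_y$ are as in
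section \ref{sec:disorder} and take their values in a compact interval $I$.

We assume a gap: in some fixed sector of the particle number, and for every
$v\in I^\Lambda$, the lowest $q$ eigenvalues of $H$ are separated from the
others by at least $\gamma>0$. Let $\Pi$ be their spectral projection, and let
$\omega_1=q^{-1}\tr(\Pi\,\cdot\,)$. Allowing $q>1$ includes fractional Hall
states.

Let $L$ be an integer with $2r_0+2\le L\le M/40$. In this section $Q_1$ and
$Q_2$ are the charges in the squares $D_1=[0,20L)^2$ and $D_2=D_1+(10L,10L)$.
The boundaries of the squares cross at $x_+=(20L,10L)$ and $x_-=(10L,20L)$. The
current into $D_1$ is
\[
i[H,Q_1]=\sum_xj_x,\qquad j_x=i[h_x,Q_1].
\]
Only $O(L)$ of the $j_x$ are non-zero, and these lie along the boundary of
$D_1$. Let $j_+$ be the sum over $\abs{x-x_+}\le2L$. The Hall conductance is
the response of $j_+$ to the wall $Q_2$, as given by the Kubo formula:
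\begin{equation}
\sigma=2\pi\lim_{\eta\downarrow0}\int_0^\infty e^{-\eta t}\,k(t)\,dt,\qquad
k(t)=\omega_1\bigl(i[Q_2,\tau_tj_+]\bigr).
\label{eq:kubo}
\end{equation}
For $q=1$ the Hall conductance is an integer, up to finite size corrections
\cite{HM,BBDF1}, and so it does not change while the gap stays open. The gap of
free fermions survives weak interactions \cite{DS}. The Haldane and Hofstadter
models with weak disorder and a weak interaction of finite range are therefore
examples with $\sigma\ne0$.

\subsection{Spreading of local observables}

We measure the spreading by
\[
\varepsilon(L,T)=\sup\sum_{y:\abs{y-x}\ge L}\ \sum_k
\E\,\norm{[\tau_tX,\psi_{y,k}]}.
\]
The supremum is over $\abs t\le T$, over $x\in\Lambda$, and over all
non-random, neutral, self-adjoint $X$ with $\norm X\le1$ that are supported
within distance $r_0$ of $x$.

\begin{theorem}
\label{thm:lattice}
Assume the gap condition and $\abs{\E\,\sigma}\ge\sigma_0>0$. There are
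constants $c_2,C_2>0$, depending only on $m,r_0,J,\gamma,\lambda,\sigma_0$,
such that
\[
\varepsilon(L,C_2L^3)\ge c_2L^{-6}.
\]
\end{theorem}

If the hypotheses hold for arbitrarily large $L$, this excludes a logarithmic
light cone, and every light cone with exponent $a<1/3$, as in corollary
\ref{cor:cone}.

\begin{proof}
Constants may now depend on the parameters listed in the theorem. We write
$\varepsilon=\varepsilon(L,T)$ and choose $T$ at the end.

\emph{The droplet.} For a single mode $\psi$, the map
$K\mapsto\psi\psi^*K\psi\psi^*+\psi^*K\psi$ describes the removal of the
particle from that mode. It is unital and completely positive, and it changes
$K$ by $\psi\psi^*[K,\psi\psi^*]+\psi^*[K,\psi]$. The maps for different modes
commute. Their product $\mathcal R_D$ over all modes in $D\subset\Lambda$ is a
contraction, and for self-adjoint $K$
\begin{equation}
\norm{\mathcal R_DK-K}\le3\sum_{z\in D}\sum_k\norm{[K,\psi_{z,k}]}.
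\label{eq:reset}
\end{equation}
Moreover, $\mathcal R_\Lambda K=\omega_0(K)1$, where $\omega_0$ is the vacuum
state. Let $D_3=\{\abs{x-x_+}\le5L\}$ and
$\omega=\omega_1\circ\mathcal R_{\Lambda\setminus D_3}$. Then
\begin{equation}
\abs{\omega(K)-\omega_1(K)}\le\norm{\mathcal R_{\Lambda\setminus D_3}K-K},
\qquad
\abs{\omega(K)-\omega_0(K)}\le\norm{\mathcal R_{D_3}K-K}.
\label{eq:states}
\end{equation}

\emph{The response to the wall.} Let $F(v)=\omega(\tau_TQ_1)$, and denote
$\sum_{y\in D_2}\partial/\partial v_y$ by a dot, so that $\dot H=Q_2$. Because
of the gap, $F$ is smooth near $I^\Lambda$. Since $\abs F\le CL^2$, lemma
\ref{lem:shift}(i) gives
\begin{equation}
\abs{\E\,\dot F}\le CL^3 .
\label{eq:upper}
\end{equation}
On the other hand, Duhamel's formula and $[Q_2,Q_1]=0$ give
\begin{equation}
\begin{gathered}
\dot F=\dot\omega_1\bigl(\mathcal R_{\Lambda\setminus D_3}\tau_TQ_1\bigr)
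+\sum_x\int_0^Tds\int_s^Tdt\;\omega(K_x),\\
K_x=i[\tau_sQ_2,\tau_tj_x].
\end{gathered}
\label{eq:Fdot}
\end{equation}
For neutral $Y$, the gap implies
$\norm{(1-\Pi)Y\Pi}\le\gamma^{-1}\norm{[H,Y]}$. As $\norm{[H,Q_2]}\le CL$, we
get $\norm{[Q_2,\Pi]}\le CL$. The operator $\dot\Pi$ is off-diagonal with
respect to $\Pi$ and satisfies $[H,\dot\Pi]=-[Q_2,\Pi]$, so
$\norm{\dot\Pi}\le CL$ as well. Its rank is at most $2q$. The first term in
\eqref{eq:Fdot} is therefore bounded by $CL\norm{Q_1}\le CL^3$.

\emph{Away from the crossings.} If $j_x\ne0$ and $\abs{x-x_\pm}>2L$ for both
signs, the indicator function of $D_2$ is constant within distance $L$ of $x$.
Since $\tau_{t-s}j_x$ commutes with the total charge,
\[
\E\,\norm{K_x}\le\sum_{\abs{y-x}\ge L}\E\,\norm{[n_y,\tau_{t-s}j_x]}
\le C\varepsilon .
\]

\emph{Near the crossings.} Let $\abs{x-x_\pm}\le2L$ and
\[
K_x'=\sum_{y\in D_2,\ \abs{y-x}<L}i[\tau_sn_y,\tau_tj_x].
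\]
As before, $\E\,\norm{K_x-K_x'}\le C\varepsilon$. Set
$D=\Lambda\setminus D_3$ in the case of $x_+$ and $D=D_3$ in the case of $x_-$.
The point $x$ and the $O(L^2)$ points $y$ in the sum all have distance at least
$L$ from $D$. By \eqref{eq:reset} and the Jacobi identity,
$\E\,\norm{\mathcal R_DK_x'-K_x'}\le CL^2\varepsilon$. By \eqref{eq:states}, we
may thus replace $\omega(K_x)$ by $\omega_1(K_x)$ near $x_+$ and by
$\omega_0(K_x)$ near $x_-$, with an expected error of at most
$CL^2\varepsilon$. But $\omega_0(K_x)=0$, because the vacuum is an eigenvector
of every neutral operator.

We now sum over $x$ and use that $\omega_1$ is stationary:
\begin{equation}
\Bigl\lvert\E\,\dot F-\E\int_0^T(T-t)\,k(t)\,dt\Bigr\rvert
\le CL^3+CT^2L^3\varepsilon .
\label{eq:lower}
\end{equation}

\emph{The Kubo term.} The blocks $\Pi Q_2\Pi$ and $\Pi j_+\Pi$ do not
contribute to $k(t)$, by cyclicity of the trace. Hence
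$k(t)=\int e^{i\xi t}d\mu(\xi)$, where $\mu$ is supported in
$\abs\xi\ge\gamma$ and has total variation at most
$2\norm{(1-\Pi)Q_2\Pi}\norm{j_+}\le CL^2$. Since
\[
\int_0^T(T-t)e^{i\xi t}\,dt=\frac{iT}\xi+\frac{1-e^{i\xi T}}{\xi^2},\qquad
\frac\sigma{2\pi}=\int\frac i\xi\,d\mu(\xi),
\]
the integral in \eqref{eq:lower} equals $T\sigma/2\pi+O(L^2)$. With
\eqref{eq:upper} we arrive at
\[
\frac{\sigma_0}{2\pi}\,T\le CL^3+CT^2L^3\varepsilon .
\]
The theorem follows on taking $T=C_2L^3$ with $C_2$ large.
\end{proof}

\appendix
\section{Commutators of slowly varying charges}
\label{sec:app}

We prove lemma \ref{lem:static}, using the familiar algebra of projected
densities \cite{GMP}. Let $a_j=Pg_jP$. Second quantization preserves
commutators, and $\tr[a_3,a_1]=0$. Wick's rule therefore gives
\begin{equation}
\Omega(Q_1,Q_2,Q_3)=\frac14\tr\bigl(a_2\,i[a_3,a_1]\bigr)
=\frac14\int g_2(x)\,b_L(x)\,dx,
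\label{eq:wick}
\end{equation}
where $b_L(x)$ is the diagonal of the integral kernel of $i[a_3,a_1]$.

The space $L^2(\R^2)$ is the tensor product of a factor for the cyclotron
motion and a factor for the guiding center. The position is $x=\Xi+Z$, where
$\Xi$ acts on the first factor and $Z$ on the second, and $[Z_1,Z_2]=i/B$ for a
suitable orientation of the plane. Thus
\[
Pe^{ik\cdot x}P=F(k)\otimes e^{ik\cdot Z},\qquad
e^{ik\cdot Z}e^{il\cdot Z}=e^{-i\vartheta}e^{i(k+l)\cdot Z},\qquad
\vartheta=\frac{k\wedge l}{2B}.
\]
Here $k\wedge l=k_1l_2-k_2l_1$, and $F(k)$ is the compression of
$e^{ik\cdot\Xi}$ to the $m$ Landau levels. It is an $m\times m$ matrix with
$\norm{F(k)}\le1$ and $\norm{F(k)-1}\le C\abs k$.

If $N$ is any $m\times m$ matrix, then
$N\otimes e^{ik\cdot Z}=(Ne^{-ik\cdot\Xi}\otimes1)\,e^{ik\cdot x}$. The first
factor commutes with the magnetic translations, and the diagonal of its kernel
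is the constant $\frac B{2\pi}\tr(NF(-k))$. Writing
$f_j(\xi)=(2\pi)^{-2}\int\hat f_j(k)e^{ik\cdot\xi}dk$, we obtain
\[
L^2b_L(L\xi)=\frac B{2\pi}\iint\frac{dk\,dl}{(2\pi)^4}\,
\hat f_3(k)\hat f_1(l)\,e^{i(k+l)\cdot\xi}\,L^2\,
\Theta\Bigl(\frac kL,\frac lL\Bigr),
\]
with
\[
\Theta(k,l)=\sin\vartheta\,\tr\bigl(\{F(k),F(l)\}F(-k-l)\bigr)
+i\cos\vartheta\,\tr\bigl([F(k),F(l)]F(-k-l)\bigr).
\]
The second trace is unchanged if the identity matrix is subtracted from each of
its three matrices. Hence, for all $k$ and $l$,
\[
\Bigl\lvert\Theta(k,l)-\frac mB\,k\wedge l\Bigr\rvert\le C(\abs k+\abs l)^3 .
\]
Since $\hat f_1$ and $\hat f_3$ decrease rapidly, it follows that
\[
L^2b_L(L\xi)\longrightarrow-\frac m{2\pi}\,\nabla f_3(\xi)\wedge\nabla f_1(\xi)
\]
uniformly in $\xi$. Also $g_2(L\xi)\to f_2(\xi)$ uniformly, with supports in a
fixed disc. By \eqref{eq:wick},
\[
\lim_{L\to\infty}\Omega(Q_1,Q_2,Q_3)
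=-\frac m{8\pi}\int f_2\,\nabla f_3\wedge\nabla f_1\,d\xi .
\]
The function $\nabla f_3\wedge\nabla f_1$ is supported in the two components of
$S_1\cap S_3$. The pair $(f_3,f_1)$ maps each component onto the unit square
with degree $\pm1$, so the integral over each is $\pm1$. On one component
$f_2=1$, and on the other $f_2=0$. This proves the lemma. \qed

\end{document}
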